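# Harmonic morphisms from four-manifolds to surfaces are locally holomorphic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a harmonic morphism from an arbitrary smooth Riemannian 4-manifold to a surface is, near every point, a complex polynomial in suitable smooth coordinates. It is also pseudo-holomorphic for a smooth local almost Hermitian structure, which proves a strong form of a conjecture of Makki and Ville. Conversely, every locally holomorphic map from a closed 4-manifold to a Riemann surface is a harmonic morphism for some metric. We deduce topological obstructions that hold for all metrics, and we show that the normal form fails in dimension five.

## 1. Introduction

Manifolds are connected, and manifolds, metrics and maps are $C^\infty$. A *harmonic morphism* is a map that pulls back local harmonic functions to harmonic functions. By Fuglede [Fu] and Ishihara [Is], a map $F$ from $(M,g)$ to a Riemann surface $N$ is a harmonic morphism if and only if, in holomorphic coordinates on $N$,

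$$g(\nabla F,\nabla F)=0,\qquad \Delta F=0. \tag{1}$$

Here $g$ is extended complex bilinearly. The regular fibres are minimal (Baird–Eells; see [BW2]). We address two basic questions: what are the singularities of such maps, and which maps occur globally?

### Previous results

In dimension three, both questions were answered by Baird [Ba] and Baird–Wood [BW1]. Locally $F$ is a power of a submersion, and the closed orientable 3-manifolds that occur are Seifert fibre spaces.

In dimension four, the local question was settled for Einstein metrics. Wood [Wo] showed that $F$ is holomorphic for an integrable Hermitian structure on its regular set, and Ville [Vi] extended this structure over all critical points. For general metrics there need be no integrable Hermitian structure making $F$ holomorphic [GS].

For an arbitrary metric, [Fu] and [Wo] show that the lowest-order Taylor term of $F$ is holomorphic. Makki and Ville [MV] conjectured that $F$ is always pseudo-holomorphic for a local almost Hermitian structure. Their theorem gives a *continuous* structure when the critical point is isolated or $M$ is closed. To our knowledge this was the strongest result for general metrics.

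We do not use the results of [MV]. The bound $|dF|\ge c|x|^{k-1}$ in their Lemma 1, where $k$ is the order of $F$, fails for $z_1^2-z_2^3$. Their argument as written therefore needs the lowest-order term to have an isolated critical point.

### New results

**Theorem A.** *Let $F:(M^4,g)\to N$ be a nonconstant harmonic morphism to a Riemann surface. Let $p\in M$, and fix a holomorphic coordinate on $N$ centred at $F(p)$.*

1. *There is a smooth chart $(z_1,z_2)$ centred at $p$ in which $F$ is a complex polynomial in $z_1,z_2$.*
2. *There is a smooth $g$-orthogonal almost complex structure $J$ near $p$ with $dF\circ J=i\,dF$.*

There is no hypothesis of analyticity, compactness or curvature, and none on the critical set. Every complex polynomial is a harmonic morphism on flat $\mathbb C^2$. Thus the singularities of harmonic morphisms $M^4\to N^2$ are exactly those of holomorphic functions of two variables, reduced or not.

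Call a smooth map $M^4\to N$ *locally holomorphic* if each point has a smooth chart in which the map is holomorphic. No compatibility between charts is required, not even of orientation.

For such a map, if nonconstant, let $\Sigma$ be the discrete set of singular points of the reduced fibres. Off $\Sigma$ the map is locally $z_1^m$, so its fibres form a smooth foliation. For a harmonic morphism all the leaves are minimal, by continuity.

**Theorem B.** *A nonconstant smooth map from a closed 4-manifold to a Riemann surface is a harmonic morphism for some smooth metric if and only if it is locally holomorphic.*

For example, an achiral Lefschetz fibration with distinct critical values is locally holomorphic for a suitable conformal structure on the base. Hence $X\#(S^2\times S^2)$ carries a nonconstant harmonic morphism to $S^2$ for every closed simply connected smooth 4-manifold $X$, by [EF].

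If $M$ is closed and oriented, the foliation gives a splitting $TM=H\oplus V$ into oriented plane bundles off $\Sigma$, with $V$ tangent to the fibres. Let $e_H,e_V\in H^2(M\setminus\Sigma)=H^2(M)$ be their Euler classes.

Each $p\in\Sigma$ has a sign, given by the orientation of its chart. It also has a multiplicity $\mu_p\ge1$, the Milnor number of the foliation (see §8). Let $q_\pm$ be the sum of the $\mu_p$ over the points of sign $\pm$.

**Theorem C.** *For a nonconstant harmonic morphism from a closed oriented $M^4$ to a Riemann surface,*

$$\chi(M)=e_H\cdot e_V+q_++q_-,\qquad 3\sigma(M)=e_H^2+e_V^2-2(q_+-q_-).$$

*Consequently, whatever the metric:*

1. *No such map exists if $b_2(M)=0$ and $b_1(M)\ge2$. This applies to $\#_k(S^1\times S^3)$ for $k\ge 2$.*
2. *If $M$ is a rational homology sphere, then $\Sigma$ consists of exactly two points, of opposite signs. At each of them $F$ has a normal form $z_1^az_2^b$ with $a,b\geq 1$.*

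### Method and conventions

In §2 we prove Theorem A for Taylor series, by commutative algebra. The difficulty in passing to smooth functions is that a flat error could split a multiple branch of the fibre into several sheets. In §5 we show that the coefficients measuring this splitting satisfy a triangular elliptic system with quadratic errors. A unique continuation lemma (§4) forces them to vanish.

*Flat* means smooth with zero Taylor series at $0$. We often use that $v/u$ is flat if $v$ is flat, $u$ is smooth and $|u|\ge c|x|^N$. Such a bound holds for $u=|u_1|^2+|u_2|^2$ when $u_1,u_2\in\mathbb C\{z_1,z_2\}$ are coprime.

## 2. The formal theorem

Take real coordinates $x$ centred at $p$ and orthonormal at $p$, and let $F(p)=0$. In this section all functions and tensors are replaced by their Taylor series over $R=\mathbb C[[x_1,\dots,x_4]]$. By strong unique continuation for harmonic functions, $F\ne0$ in $R$.

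Using an orthonormal frame, identify complex tangent vectors with $2\times2$ matrices so that $g(v,v)=\det v$. Over any field $k\supset\mathbb C$, the null vectors are the tensors $a\otimes b$. The totally null planes have the form $a\otimes k^2$ or $k^2\otimes b$, and no plane has both forms.

Put $X=\nabla F$. The first equation in (1) gives

$$XF=0,\qquad \nabla_XX=\tfrac12\nabla g(X,X)=0. \tag{2}$$

Since $R$ is a unique factorization domain and $\det X=0$, we can write

$$X=h\,\alpha\otimes\beta,$$

where $h\in R$ and each of $\alpha=(\alpha_0,\alpha_1)$ and $\beta=(\beta_0,\beta_1)$ is a coprime pair.

**Proposition 2.1.** *Either $\alpha(0)\ne0$ or $\beta(0)\ne0$.*

*Proof.* Suppose both vanish. Then $I_\alpha=(\alpha_0,\alpha_1)$ and $I_\beta=(\beta_0,\beta_1)$ are proper ideals, and all their minimal primes have height two.

**Step 1: the two ideals have no common minimal prime.** Let $\mathfrak p$ be a minimal prime of $I_\alpha$, with residue field $k$. By the Jacobian criterion for power series rings in characteristic zero [Mat, §30], the tangent space

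$$T_{\mathfrak p}=\{v\in k^4: du(v)=0\text{ for all }u\in\mathfrak p\}$$

has dimension two. We show that it has the form $k^2\otimes b$. By symmetry, a minimal prime of $I_\beta$ has a tangent space of the other form, and Step 1 follows.

Let $\mu=\alpha_1/\alpha_0$. Coprimality gives $R[\mu]\cong R[T]/(\alpha_0T-\alpha_1)$. So $\mathfrak pR[\mu]$ is prime, with quotient $(R/\mathfrak p)[T]$. Choose a valuation ring of $\operatorname{Frac}R$ containing $R[\mu]$ and centred at this prime. After interchanging $\beta_0$ and $\beta_1$ if necessary, it contains $\nu=\beta_1/\beta_0$.

Let $\mathfrak q$ be its centre in $B=R[\mu,\nu]$. Then $\mathfrak q\cap R=\mathfrak p$, and the residue $\bar\mu$ is transcendental over $k$. The dimension inequality [Mat, Theorem 15.5] says

$$\operatorname{ht}\mathfrak q+\operatorname{trdeg}_k k(\mathfrak q)\le\operatorname{ht}\mathfrak p=2,$$

so $\operatorname{ht}\mathfrak q\le1$. The nonzero element $\phi=h\alpha_0\beta_0$ lies in $\mathfrak q$. Hence $\mathfrak q$ is a minimal prime of $\phi B$.

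Consider the derivation $D=X/\phi=(1,\mu)\otimes(1,\nu)$. It maps $R$ into $B$. The frame components of $X$ are $\phi,\phi\mu,\phi\nu,\phi\mu\nu$. By (2), the derivative of each component along $X$ is a quadratic form in the components with coefficients in $R$. Therefore

$$D\phi,\quad D(\phi\mu),\quad D(\phi\nu)\in\phi B.$$

It follows that $D$ preserves both $B$ and $\phi B$.

It also preserves $\mathfrak q$. Indeed, for $u\in\mathfrak q$ take the least $n\geq 1$ with $u^n\in\phi B_{\mathfrak q}$. Then $nu^{n-1}Du\in\phi B_{\mathfrak q}$, so $Du$ is not a unit in $B_{\mathfrak q}$.

In particular $D\mathfrak p\subset\mathfrak q$, which means

$$(1,\bar\mu)\otimes(1,\bar\nu)\in T_{\mathfrak p}\otimes_k k(\mathfrak q).$$

If $g$ were nonzero on $T_{\mathfrak p}$, its null directions would be algebraic over $k$. Since $\bar\mu$ is transcendental, $T_{\mathfrak p}$ is totally null. For the same reason it is not of the form $a\otimes k^2$. This proves Step 1.

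**Step 2: a contradiction.** Let $P$ be the lowest homogeneous part of $F$, of degree $d$. Then $\sum(\partial_iP)^2=0$.

The polynomial $P$ does not vanish on the whole null cone. Otherwise $P=Q^jP_1$ with $Q=\sum x_i^2$, $j\ge1$ and $Q\nmid P_1$, and then

$$\sum(\partial_iP)^2\equiv4j(j+\deg P_1)\,Q^{2j-1}P_1^2\not\equiv0 \pmod{Q^{2j}}.$$

Make generic constant changes of basis in the two factors $\mathbb C^2$. We can arrange that:

- $P\big((1,0)\otimes(1,0)\big)\ne0$;
- $\alpha_1$ lies in no minimal prime of $I_\beta$;
- $\beta_1$ lies in no minimal prime of $I_\alpha$.

The last two conditions are possible by Step 1.

By (2), $(\nabla^dF)(X,\dots,X)=X^dF=0$. Divide by $h^d$ and expand in the components of $\alpha$ and $\beta$. The coefficient of $(\alpha_0\beta_0)^d$ is a unit, so

$$(\alpha_0\beta_0)^d\in(\alpha_1,\beta_1).$$

A minimal prime of the proper ideal $(\alpha_1,\beta_1)$ therefore contains $I_\alpha$ or $I_\beta$. It has height at most two by Krull's theorem, so it is a minimal prime of $I_\alpha$ or of $I_\beta$. But it contains both $\alpha_1$ and $\beta_1$, contradicting the choice of bases. ∎

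After transposing and changing basis if necessary, we assume from now on that $\alpha_0$ is a unit.

**Corollary 2.2.** *There is a smooth chart $(z_1,z_2)$ centred at $p$ in which $g$ is Hermitian at $0$ and the Taylor series of $F$ lies in $\mathbb C[[z_1,z_2]]$.*

*Proof.* The formal fields $Y_0=\alpha\otimes(1,0)$ and $Y_1=\alpha\otimes(0,1)$ are orthogonal to $X$, so they annihilate $F$. At $0$ they span a totally null plane $\Pi$. As $g$ is positive definite, $\Pi\cap\bar\Pi=0$.

Choose independent complex linear forms $w_1,w_2$ vanishing on $\Pi$. Then $R=\mathbb C[[w,\bar w]]$. The homomorphism

$$\Phi:R\to\mathbb C[[w,s_0,s_1]],\qquad u\mapsto\big(e^{s_0Y_0}e^{s_1Y_1}u\big)\big|_{\bar w=0},$$

has invertible linear part, so it is an isomorphism. It sends $F$ to a series $f(w)$.

Thus $F=f(z_1,z_2)$, where $z_i=\Phi^{-1}(w_i)=w_i+O(|x|^2)$. By Borel's theorem the $z_i$ are Taylor series of smooth functions. These form a chart with $T_0^{0,1}=\Pi$. ∎

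## 3. Changing the factors of a plane curve germ

The next lemma is in the spirit of Shiota [Sh]. Its proof is the standard argument for Tougeron's implicit function theorem [To].

**Lemma 3.1.** *Let $f=\prod_{i=1}^k f_i^{m_i}$, with pairwise non-associate irreducible $f_i\in\mathbb C[[z_1,z_2]]$. Consider the equations*

$$f_i(z+\xi)=e^{\eta_i}F_i\quad(1\le i\le k),\qquad\sum m_i\eta_i=0, \tag{3}$$

*which imply $f(z+\xi)=\prod F_i^{m_i}$.*

*(a) If $F_i\in\mathbb C[[z]]$ agrees with $f_i$ to sufficiently high order, then (3) has a formal solution with $\xi,\eta=O(|z|^2)$.*

*(b) If the $f_i$ are polynomials and the $F_i$ are smooth germs with $F_i-f_i$ flat, then (3) has a flat solution.*

*Proof.* Put $y=(\xi,\eta)$, subject to $\sum m_i\eta_i=0$, and $\epsilon=(F_i-f_i)_i$. The equations take the form $Ay+Q(z,y)=\epsilon$, where $Q=O(|y|^2)$ and

$$(Ay)_i=df_i(\xi)-\eta_if_i.$$

We claim that $A$ is surjective over the residue field of every nonmaximal prime of $\mathbb C[[z]]$. A relation among its rows reads

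$$\sum\lambda_i\,df_i=0,\qquad \lambda_if_i=cm_i.$$

If $c\ne0$, then $f\ne0$ and $df=0$ in that field. This is impossible both generically and along a formal branch through $0$. If $c=0$, then $\lambda_i=0$ unless $f_i$ vanishes. At most one $f_i$ vanishes, and $df_i\not\equiv0$ modulo $f_i$. So $\lambda=0$, which proves the claim.

Hence for some $n\ge2$ there are matrices $M_j$ with $AM_j=d_jI$, where $d_j=z_j^n$. In case (b) they can be chosen convergent.

Write $\epsilon=d_1^2\epsilon_1+d_2^2\epsilon_2$ with $\epsilon_j(0)=0$. In case (b), take the flat functions $\epsilon_j=\epsilon\,\bar d_j^{\,2}/(|d_1|^4+|d_2|^4)$.

Substitute $y=d_1y_1+d_2y_2$. Then $Q=\sum d_jd_lQ_{jl}(z,y_1,y_2)$, with $Q_{jl}$ vanishing to second order in $(y_1,y_2)$. It suffices to solve

$$y_j+\sum_lM_lQ_{jl}=M_j\epsilon_j\qquad(j=1,2).$$

The formal, respectively holomorphic, implicit function theorem gives $(y_1,y_2)$ as a function of $(z,\epsilon_1,\epsilon_2)$ vanishing when $\epsilon_1=\epsilon_2=0$. Both assertions follow. ∎

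## 4. Unique continuation with quadratic errors

Write $t=t^1+it^2=re^{i\theta}$. Let $\mathcal S$ be the ring of germs along $r=0$ of smooth complex functions of $(r,\theta)\in[0,r_0)\times S^1$. Put $\mathcal M=\mathcal S[1/r]$.

The ring $\mathcal M$ contains all smooth germs in $t$ and is stable under $\partial_a=\partial/\partial t^a$. A *differential ideal* is an ideal stable under $\partial_1$ and $\partial_2$.

**Lemma 4.1.** *Let $y_0,\dots,y_p$ be flat germs. Let $\mathcal J_j\subset\mathcal M$ be the differential ideal generated by $y_0,\dots,y_j$, with $\mathcal J_{-1}=0$. Suppose that*

$$P_jy_j\in\mathcal J_{j-1}+\mathcal J_p^2\qquad(0\le j\le p), \tag{4}$$

*where each $P_j$ is either the identity or an operator*

$$A^{ab}\partial_a\partial_b+B_j^a\partial_a+C_j,\qquad A^{ab}-\delta^{ab}\in r\mathcal S,\quad B^a_j\in\mathcal S,\quad C_j\in r^{-1}\mathcal S, \tag{5}$$

*with a common real symmetric matrix $A$. Then all $y_j$ vanish near $0$.*

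The right side of (4) may contain derivatives of any order and poles of any order.

*Proof.* The matrix $A$ is Lipschitz. We use the Carleman estimate of Escauriaza–Vessella in the form given in [NRT]. It provides a disc $D$ and a Lipschitz function $w$ comparable to $r$ such that, for large $\tau$ and $u\in C_c^\infty(D\setminus0)$,

$$\int\big(\tau w^{1-2\tau}|\nabla u|^2+\tau^3w^{-1-2\tau}|u|^2\big)\le C\int w^{2-2\tau}|\operatorname{div}(A\nabla u)|^2.$$

The lower-order terms in (5) are absorbed for large $\tau$, giving

$$\|w^{-\tau}u\|_{L^2}\le\|w^{-\tau}P_ju\|_{L^2}. \tag{6}$$

By a cutoff argument, (6) also holds for flat $u\in C_c^\infty(D)$. It is trivial when $P_j$ is the identity.

Cut off the $y_j$ so that they have compact support in $D$. The finitely many identities expressing (4) still hold on some set $\{w\le\delta\}$. For $\Lambda\ge\max(2,1/\delta)$ put

$$\|u\|_{\tau,\Lambda}=\|(\Lambda w)^{-\tau}u\|_{L^2(D)}.$$

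Write $E\lesssim E'$ if $E\le(\tau\Lambda)^NE'$ with $N$ independent of $\tau$ and $\Lambda$. Throughout, $\tau$ exceeds a threshold independent of $\Lambda$. Fix $\vartheta\in(0,1)$ with $2\vartheta^{p+1}\ge3/2$.

**Interpolation.** Fix $u\in C_c^\infty(D)$ and an integer $k\geq 0$. We claim that, for $\tau\le\sigma\le2\tau$,

$$\|u\|_{\sigma,\Lambda}\lesssim1\quad\Longrightarrow\quad r^{-k}|\partial^\beta u|\lesssim(\Lambda w)^{\vartheta\sigma}\ \text{ on }\{\Lambda w\le1\},\quad|\beta|\le k. \tag{7}$$

Taylor's formula and equivalence of norms on polynomials give, for every fixed $K$ and all $0<s\le1$,

$$|\partial^\beta u(t)|\le C\big(s^{-k-1}\|u\|_{L^2(B(t,s))}+s^K\big).$$

Put $W=\Lambda w(t)\le1$ and choose

$$\eta=\frac{1-\vartheta}{2k+2},\qquad K\ge\frac1\eta,\qquad s=\frac{W^{\eta\sigma}}{\tau\Lambda}.$$

For large $\tau$ we have $s\le w(t)/\tau$. So $w\le(1+C/\tau)w(t)$ on the ball, and $\|u\|_{L^2(B(t,s))}\lesssim W^\sigma$. Hence $|\partial^\beta u(t)|\lesssim W^{(1+\vartheta)\sigma/2}$. Since $r^{-k}\lesssim W^{-k}$, (7) follows for large $\tau$.

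**Iteration.** Suppose that

$$\|y_j\|_{\tau,\Lambda}\le1\quad\text{for all }j. \tag{8}$$

By (7), the quadratic terms in (4) are $\lesssim(\Lambda w)^{2\vartheta\tau}$ on $\{\Lambda w\le1\}$.

Put $\sigma_j=2\vartheta^{j+1}\tau$. We show by induction on $j$ that $\|y_j\|_{\sigma_j,\Lambda}\lesssim1$. By (7) and the inductive hypothesis, the terms in $\mathcal J_{j-1}$ are $\lesssim(\Lambda w)^{\sigma_j}$ on $\{\Lambda w\le1\}$. So $|P_jy_j|\lesssim(\Lambda w)^{\sigma_j}$ there. The same bound holds on the rest of $D$, because $P_jy_j$ is bounded. Now (6) completes the induction.

As $\sigma_j\ge3\tau/2$, we obtain

$$\|y_j\|_{3\tau/2,\Lambda}\le\|y_j\|_{\sigma_j,\Lambda}+\|y_j\|_{L^2}\le(\tau\Lambda)^N$$

for a fixed $N$. Thus (8) holds again with

$$\tau'=\tfrac32\tau,\qquad\Lambda'=\Lambda(\tau\Lambda)^{N/\tau}.$$

By flatness, (8) holds for one large $\tau$ and some $\Lambda$. Iterate. The numbers $\tau$ grow geometrically, and

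$$\log\Lambda'=(1+N/\tau)\log\Lambda+N\tau^{-1}\log\tau.$$

So the numbers $\Lambda$ stay below some $\Lambda_\infty$. Letting $\tau\to\infty$ in (8) gives $y_j=0$ on $\{\Lambda_\infty w<1\}$. ∎

## 5. Multiple branches do not split

**Proposition 5.1.** *Let $F$ satisfy (1) near $0\in\mathbb C^2$, for a smooth metric that is Hermitian at $0$. Suppose that $F-\varphi^mv$ is flat, where $\varphi,v$ are holomorphic germs, $\varphi$ is irreducible, $\varphi\nmid v$ and $m\geq 1$. Put $S=\{\varphi=0\}$.*

*Let $Z$ be a smooth complex vector field such that $Z(0)$ has type $(1,0)$ and does not lie in the tangent line of $S$. If $Z^{m-1}F=0$ on $S$, then all derivatives of $F$ of order less than $m$ vanish on $S$ near $0$.*

*Proof.* **Step 1: Fermi coordinates.** Let $\gamma(t)$ be the normalization of $S$ precomposed with $t\mapsto t^m$. Write $\gamma=t^n\gamma_1(t)$ with $\gamma_1(0)\ne0$, and scale $t$ so that $|\gamma_1(0)|_g=1/n$.

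The tangent planes $\mathbb C\cdot t^{1-n}\gamma'(t)$ extend smoothly to $t=0$. Choose a smooth orthonormal normal frame $e_1(t),e_2(t)$ such that $\mathbf n=(e_1-ie_2)/2$ has type $(1,0)$ at $t=0$. The map

$$\Psi(t,\zeta)=\exp_{\gamma(t)}\big(\operatorname{Re}\zeta\;e_1(t)+\operatorname{Im}\zeta\;e_2(t)\big)$$

is smooth near $(0,0)$. It is a local diffeomorphism at $(t,0)$ for $t\ne0$. We pull everything back by $\Psi$ and expand formally in $\zeta,\bar\zeta$.

For $t'$ near the unit circle, the map $r^{-n}\Psi(rt',r^n\zeta')$ is smooth up to $r=0$. Hence $r^{-2n}\Psi^*g$, written in the coordinates $(t',\zeta')$, is a family of metrics smooth up to $r=0$. Its limit is

$$|t'|^{2n-2}|dt'|^2+|d\zeta'|^2. \tag{9}$$

Evaluating at $t'=e^{i\theta}$ shows that the coefficients of $g^{-1}$, $\Delta$ and $Z$ lie in $\mathcal M[[\zeta,\bar\zeta]]$.

The Gauss lemma for tubes says

$$\zeta\nabla\bar\zeta+\bar\zeta\nabla\zeta=2\zeta\partial_\zeta+2\bar\zeta\partial_{\bar\zeta}.$$

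Hence $\nabla\bar\zeta=2\partial_\zeta-\bar\zeta Y$ and $\nabla\zeta=2\partial_{\bar\zeta}+\zeta Y$ for a formal vector field $Y$. Computing $g^{\zeta\bar\zeta}$ from both expressions shows that $\zeta$ divides $Y(\zeta)$. Setting $\bar\zeta=0$ formally, we get

$$g^{\zeta\bar\zeta}=2,\qquad g^{\bar\zeta\bar\zeta}=g^{\bar\zeta a}=0,$$

$$g^{\zeta\zeta}=p\zeta^2+O(\zeta^3),\qquad g^{\zeta a}=q^a\zeta+O(\zeta^2),\qquad g^{ab}=h^{ab}+O(\zeta),$$

$$\Delta\zeta=H+K\zeta+O(\zeta^2),\qquad\Delta t^a=l^a+O(\zeta).$$

Here $a,b$ refer to $t^1,t^2$, and the formulas define $p,q^a,h^{ab},H,K,l^a\in\mathcal M$.

For the rescaled metric, the corresponding coefficients other than $H$ are

$$r^{2n-2}h^{ab},\quad r^{2n-1}q^a,\quad r^{2n-1}l^a,\quad r^{2n}p,\quad r^{2n}K.$$

For (9), on $|t'|=1$, the first equals $\delta^{ab}$ and the others vanish. With $\varrho=r^{2n-2}$ we conclude that

$$\varrho h^{ab}-\delta^{ab}\in r\mathcal S,\qquad\varrho q^a,\ \varrho l^a\in\mathcal S,\qquad\varrho p,\ \varrho K\in r^{-1}\mathcal S. \tag{10}$$

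**Step 2: the unknowns.** Write

$$F\circ\Psi\sim\sum c_{jk}(t)\zeta^j\bar\zeta^k,\qquad c_j=c_{j0}.$$

The $c_{jk}$ are smooth, and they are flat for $j+k<m$. We must show that these flat coefficients vanish.

Up to a flat function, $c_m=v(\gamma)\,\big(d\varphi_\gamma(\mathbf n)\big)^m$. The covector $d\varphi_{\gamma(t)}$ is a power of $t$ times a nonvanishing holomorphic covector. At $t=0$ this covector annihilates the tangent line, so it does not annihilate $\mathbf n(0)$. The order of $v\circ\gamma$ is divisible by $m$. Therefore $c_m=t^{m\ell}u(t)$, with $\ell$ an integer, $u$ smooth and $u(0)\ne0$. So $c_m$ is a unit of $\mathcal M$, and

$$\kappa:=\frac{dc_m}{m\,c_m}=\ell\,\frac{dt}{t}+\text{a smooth form}. \tag{11}$$

Let $\mathcal I_d$ be the differential ideal generated by the $c_{jk}$ with $j+k\le d$, with $\mathcal I_{-1}=0$. Put

$$\mathcal I=\mathcal I_{m-1},\qquad\mathcal K_d=\mathcal I_{d-1}+\mathcal I^2\quad(0\le d<m).$$

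These are differential ideals, so (1) can be reduced modulo each of them.

**Step 3: algebraic relations.** Let $F_d$ be the part of degree $d$ in $(\zeta,\bar\zeta)$. Then

$$g(\nabla F_d,\nabla F_e)=2\big(\partial_\zeta F_d\,\partial_{\bar\zeta}F_e+\partial_{\bar\zeta}F_d\,\partial_\zeta F_e\big)+\text{terms of degree}>d+e-2.$$

Modulo $\mathcal I$, the first equation of (1) in degree $2m-2$ gives $\partial_\zeta F_m\,\partial_{\bar\zeta}F_m\equiv0$. The first factor has unit leading coefficient as a polynomial in $\zeta$, so it is not a zero divisor. Thus $F_m\equiv c_m\zeta^m$ modulo $\mathcal I$.

Now let $1\le d<m$. Modulo $\mathcal K_d$, only the pair $(F_d,F_m)$ contributes in degree $m+d-2$. This gives $mc_m\zeta^{m-1}\partial_{\bar\zeta}F_d\equiv0$, that is,

$$c_{jk}\in\mathcal K_{j+k}\qquad(k\ge1,\ j+k<m). \tag{12}$$

By (12), on $\zeta=\bar\zeta=0$ we have

$$0=Z^{m-1}F\equiv(m-1)!\,(Z\zeta)^{m-1}c_{m-1}\pmod{\mathcal K_{m-1}}.$$

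The function $Z\zeta=g(Z,e_1+ie_2)$ is smooth in $t$ and nonzero at $0$. Hence

$$c_{m-1}\in\mathcal K_{m-1}. \tag{13}$$

**Step 4: elliptic relations.** Put $\phi=\sum c_j\zeta^j$ and $\psi=\sum c_{j1}\zeta^j$. At $\bar\zeta=0$, equations (1) read

$$4\phi_\zeta\psi+g^{\zeta\zeta}\phi_\zeta^2+2g^{\zeta a}\phi_\zeta\phi_a+g^{ab}\phi_a\phi_b=0, \tag{14}$$

$$4\psi_\zeta+g^{\zeta\zeta}\phi_{\zeta\zeta}+2g^{\zeta a}\phi_{\zeta a}+g^{ab}\phi_{ab}+(\Delta\zeta)\phi_\zeta+(\Delta\bar\zeta)\psi+(\Delta t^a)\phi_a=0. \tag{15}$$

Fix $j<m$ and work with Laurent series in $\zeta$ over $\mathcal M/\mathcal K_j$. Write $\phi=\phi^0+\epsilon$, where

$$\phi^0=\sum_{i\ge m}c_i\zeta^i,\qquad\epsilon=\sum_{j\le i<m}c_i\zeta^i.$$

Any product of two derivatives of $\epsilon$ is zero. The series $\phi^0_\zeta$ is invertible, and $\phi^0_a/\phi^0_\zeta=\kappa_a\zeta+O(\zeta^2)$. So $\phi_\zeta$ is invertible, and

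$$\frac{g^{ab}\phi_a\phi_b}{\phi_\zeta}=g^{ab}\left(\frac{\phi^0_a\phi^0_b}{\phi^0_\zeta}+2\frac{\phi^0_a}{\phi^0_\zeta}\epsilon_b-\frac{\phi^0_a\phi^0_b}{(\phi^0_\zeta)^2}\epsilon_\zeta\right).$$

Divide (14) by $\phi_\zeta$ and solve for $\psi$. The terms not involving $\epsilon$ are $O(\zeta^{m+1})$, so

$$4\psi=-\big(jp\,c_j+2q^a\partial_ac_j+2h^{ab}\kappa_a\partial_bc_j-jh^{ab}\kappa_a\kappa_b\,c_j\big)\zeta^{j+1}+O(\zeta^{j+2}).$$

Insert this in (15) and take the coefficient of $\zeta^j$. The result is

$$L_jc_j+(j+1)Hc_{j+1}\in\mathcal K_j, \tag{16}$$

where

$$L_j=h^{ab}\partial_a\partial_b+\big(l^a-2q^a-2(j+1)h^{ab}\kappa_b\big)\partial_a+j\big(K-2p+(j+1)h^{ab}\kappa_a\kappa_b\big).$$

For $j=m-1$, (16) shows that $H\in\mathcal I$. For $j\le m-2$ we then have $Hc_{j+1}\in\mathcal I^2$, so

$$L_jc_j\in\mathcal K_j\qquad(0\le j\le m-2). \tag{17}$$

**Step 5: removing the pole.** Put $s=(j+1)\ell$. Use (10), (11) and the fact that $dt$ is null for $\delta^{ab}$. They give

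$$\varrho L_j=4\partial_t\partial_{\bar t}-\frac{4s}{t}\partial_{\bar t}+E,$$

where the coefficients of $E$ of orders $2,1,0$ lie in $r\mathcal S$, $\mathcal S$, $r^{-1}\mathcal S$ respectively. Conjugation by $t^s$ preserves this class of errors, and

$$t^{-s}\Big(4\partial_t\partial_{\bar t}-\frac{4s}{t}\partial_{\bar t}\Big)t^s=4\partial_t\partial_{\bar t}.$$

Hence $t^{-s}\varrho L_jt^s$ has the form (5), with $A^{ab}=\varrho h^{ab}$.

For $j\le m-2$, replace $c_j$ by the flat function $t^{-(j+1)\ell}c_j$. This changes none of the ideals. List all the unknowns of total degree less than $m$ in order of increasing degree. Relations (12), (13) and (17) then give the hypotheses of Lemma 4.1, so all these unknowns vanish near $0$. ∎

## 6. Proof of Theorem A

Apply Corollary 2.2, and then Lemma 3.1(a) with the $F_i$ equal to truncations of the irreducible factors. By Borel's theorem we obtain a smooth chart in which $g$ is Hermitian at $0$ and

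$$F=f+\text{flat},\qquad f=\prod f_i^{m_i}.$$

Here the $f_i$ are polynomials defining distinct irreducible branches $S_i$. After a complex linear change, $Z=\partial/\partial z_1$ is tangent to none of them at $0$.

**Centring the branches.** Fix $i$. We have $Z^{m_i-1}f=u_if_i$, where

$$u_i\equiv m_i!\,(Zf_i)^{m_i-1}f/f_i^{m_i}\pmod{f_i}.$$

So $u_i$ and $f_i$ are coprime. Put $\rho=|u_i|^2+|f_i|^2$ and $e=Z^{m_i-1}(F-f)$. The function

$$s=\frac{2e/\rho}{1+\sqrt{1+4e\,\bar u_i\bar f_i/\rho^2}}$$

is flat and solves $\rho s+\bar u_i\bar f_is^2=e$. Therefore

$$Z^{m_i-1}F=(u_i+s\bar f_i)(f_i+s\bar u_i).$$

Call the second factor $F_i$. Apply Lemma 3.1(b) to all the $F_i$ at once, and take $z+\xi$ as the new chart. In this chart $F-f$ is still flat, $Z$ is a smooth field with unchanged value at $0$, and

$$Z^{m_i-1}F=U_if_i,\qquad U_i-u_i\ \text{flat}. \tag{18}$$

In particular $U_i\ne0$ on $S_i\setminus0$ near $0$. By Proposition 5.1, all derivatives of $F$ of order less than $m_i$ vanish on $S_i$.

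**Formal divisibility at nearby points.** Let $x\in S_i\setminus0$ be near $0$. By Corollary 2.2 applied at $x$, the Taylor series of $F$ at $x$ is $\tilde f(w_1,w_2)$ in some smooth chart $w$.

Take a regular real curve in $S_i$ through $x$. Its Taylor series in the chart $w$ parametrizes a nonsingular formal complex curve $G(w)=0$. All derivatives of $\tilde f$ of order less than $m_i$ vanish on it, so $G^{m_i}$ divides $\tilde f$.

By (18), $G$ divides the Taylor series of $f_i$ at $x$. Both have order one, so they are associates. Hence $f$ divides $F$ formally at $x$. This is also true at $0$, and trivially wherever $f\ne0$.

**Smooth divisibility.** A smooth function that is formally divisible at every point by a real analytic function is smoothly divisible by it (Łojasiewicz, Hörmander, Whitney; see [Mal, Chapter VI, Theorem 1.1]). Apply this to the real and imaginary parts of $F\bar f$, with divisor $|f|^2$. We get $F=uf$ with $u$ smooth, and $u-1$ is necessarily flat.

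Apply Lemma 3.1(b) once more, with $F_1=u^{1/m_1}f_1$ and $F_i=f_i$ for $i>1$. This gives a chart in which $F=f$, and proves part 1.

**The almost Hermitian structure.** In this chart,

$$dF=\Big(\prod f_i^{m_i-1}\Big)\omega,\qquad\omega=\Big(\prod f_i\Big)\sum m_i\frac{df_i}{f_i}. \tag{19}$$

The holomorphic form $\omega$ has at most an isolated zero at $0$. Its metric dual $W$ is a smooth null vector field with $|W|\ge c|z|^N$.

View $W$ as a matrix with rows $W_0,W_1$, as in §2. Since $\alpha_0$ is a unit, there is a smooth function $\mu'$ with Taylor series $\alpha_1/\alpha_0$. Cancelling the scalar factor in (19) at the level of Taylor series shows that $W_1-\mu'W_0$ is flat. In particular $|W_0|\ge c'|z|^N$.

As $\det W=0$, off the origin we have $W_1=\mu W_0$, where

$$\mu=\mu'+\frac{(W_1-\mu'W_0)\cdot\overline{W_0}}{|W_0|^2}.$$

The last term is flat, so $\mu$ extends smoothly over $0$.

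The smooth totally null plane field $(1,\mu)\otimes\mathbb C^2$ is the $(0,1)$-bundle of a smooth orthogonal almost complex structure $J$. It contains $\nabla F$, so it annihilates $F$. Thus $dF\circ J=i\,dF$, which proves part 2. ∎

## 7. Proof of Theorem B

Necessity is Theorem A. For sufficiency we combine the Rummler–Sullivan description of minimal foliations by relatively closed forms [Su] with a patching argument like that of Thurston and Gompf (see [GoS, §10.2]). If $M$ is nonorientable, the forms $\chi_i,\chi,\eta_{ij}$ below and their ingredients take values in its orientation bundle. Nothing else changes.

Let $F$ be nonconstant and locally holomorphic. It is open, and $\Sigma$ and the set of critical values are finite. Let $V$ be the tangent bundle of the foliation on $M\setminus\Sigma$. The local submersions $z$ with $F=z^m$ give $TM/V$ an orientation and a conformal structure.

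**Reduction to connected fibres.** Let $C$ be a component of a fibre. Take a small coordinate disc $D$ centred at $F(C)$, and let $U$ be the component of $F^{-1}(D)$ containing $C$. Then $U\setminus C$ is connected and is a fibre bundle over $D\setminus0$.

If its fibres have $d$ components, then $F=G^d$ on $U\setminus C$, where $G$ has connected fibres. By Riemann's extension theorem, $G$ extends holomorphically across $C$ in each chart. These maps $G$ make the space of fibre components a Riemann surface, holomorphic over $N$. Postcomposition with a holomorphic map preserves (1). We may therefore assume that the fibres are connected.

**A closed form near each fibre.** Let $C=F^{-1}(c)$. Near each point of $C\cap\Sigma$, take the Euclidean Kähler form of the chart, signed so as to be positive on $V$. Cutting off primitives gives an exact form $\Omega$ on $M$ that agrees with these forms on a union $B$ of small balls.

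Choose a nonnegative compactly supported 2-form on the surface $C\setminus\Sigma$ that is positive on $C\setminus B$. Pull it back to a thin tubular neighbourhood and extend it by zero near $\Sigma$. This gives a closed form $\Omega'$ near $C$.

For small $\varepsilon>0$, the form $\Omega'+\varepsilon\Omega$ is positive on $V$ along $C\setminus\Sigma$, and near $C\cap\Sigma$ it equals $\varepsilon\Omega$. So it is positive on $V$ over a disc $D_c$ about $c$. Choose this disc so that $D_c\setminus c$ contains no critical value.

By Stokes' theorem, the form has the same integral over all regular fibres above $D_c$. Normalize this integral to $1$ and call the result $\chi_c$.

**Patching.** Take a finite subcover $D_i$, with forms $\chi_i$, and a subordinate partition of unity $\rho_i$. For $i\ne j$ there are no critical values in $D_i\cap D_j$, and $\chi_i-\chi_j$ is exact on each fibre there.

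Using the fibrewise Green operator, choose smooth 1-forms $\eta_{ij}$ with $d\eta_{ij}=\chi_i-\chi_j$ on each such fibre. Put $\eta_{ii}=0$ and

$$\chi=\sum_i(\rho_i\circ F)\chi_i+\sum_{i,j}F^*(\rho_j\,d\rho_i)\wedge\eta_{ij}.$$

This form is positive on $V$. Near each point of $\Sigma$ it is a constant multiple of the Euclidean Kähler form. Since $\sum\rho_j=1$,

$$d\chi=\sum_{i,j}F^*(\rho_j\,d\rho_i)\wedge(\chi_i-\chi_j-d\eta_{ij})+\sum_{i,j}F^*(d\rho_j\wedge d\rho_i)\wedge\eta_{ij}.$$

The forms $\chi_i-\chi_j-d\eta_{ij}$ vanish on fibres, so $dF\wedge d\chi=0$.

**The metric.** Let $H$ be the $\chi$-orthogonal complement of $V$. Choose a metric $g_0$ on $M$ that near $\Sigma$ is the Euclidean metric with Kähler form $\pm\chi$. Define $g$ on $M\setminus\Sigma$ by three conditions:

- $H\perp V$;
- $g|_V$ is conformal to $g_0|_V$ and has area form $\chi|_V$;
- $g|_H$ lies in the transverse conformal class and has the same area form as $g_0|_H$.

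Near $\Sigma$ we have $g=g_0$, so $g$ extends smoothly to $M$. By construction $g(\nabla F,\nabla F)=0$ and $*dF=-i\,dF\wedge\chi$. Hence $d{*dF}=0$, and (1) holds. ∎

## 8. Proof of Theorem C

The argument follows the index count for achiral Lefschetz fibrations in [GoS, §8.4]. Theorem A makes it applicable to every harmonic morphism.

At $p\in\Sigma$ write the form in (19) as $\omega=\omega_1dz_1+\omega_2dz_2$, and define

$$\mu_p=\dim_{\mathbb C}\mathbb C\{z\}/(\omega_1,\omega_2).$$

On a small sphere about $p$, the vectors

$$(\omega_2,-\omega_1)/|\omega|,\qquad(\bar\omega_1,\bar\omega_2)/|\omega|$$

form an $SU(2)$-frame that trivializes $V$ and a complement of $V$. Use these frames to extend $H$ and $V$ over $M$. Their sum has Euler number $e_H\cdot e_V$ and Pontryagin number $e_H^2+e_V^2$.

The bundle $TM$ is obtained from this sum by regluing along the spheres. At a positive point, the change is that of an $SU(2)$-bundle over $S^4$ whose Euler number $c_2$ is the index of $(\omega_2,-\omega_1)$, namely $\mu_p$. Its Pontryagin number is $-2c_2=-2\mu_p$.

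At a negative point, the index is the same and the Pontryagin number changes sign. These contributions depend only on the plane field, so $\mu_p$ and the sign of $p$ do not depend on the chart. Summing and using $p_1[M]=3\sigma(M)$ gives both formulas.

If $b_2=0$, they reduce to

$$q_+=q_-=\tfrac12\chi(M)=1-b_1(M).$$

This proves assertion 1. If also $b_1=0$, there is exactly one point of each sign, and $\mu_p=1$ at both.

At such a point the linear part of $\omega$ is nondegenerate. Contracting (19) with the Euler field shows that $\operatorname{ord}\omega=\operatorname{ord}\prod f_i-1$. So the reduced fibre has multiplicity two. If its tangent cone were a double line $z_1^2=0$, the linear part of $\omega$ would be a multiple of $z_1dz_1$, which is degenerate. Hence there are two smooth transverse branches, and $F=f_1^{m_1}f_2^{m_2}$ in the chart $(f_1,f_2)$. ∎

## 9. The normal form fails in dimension five

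On $\mathbb C^2\times\mathbb R$, with coordinates $(x,y,s)$, put

$$F=x^4+2s\,x^2y^2+y^4,\qquad b=1-s^2,\qquad c=1+\tfrac1{16}(|x|^2+|y|^2).$$

The divergence-free fields $U=y\partial_x-sx\partial_y$ and $V=x\partial_y-sy\partial_x$ satisfy

$$UF\cdot VF=4b^2F_s^2,\qquad(UV+VU)F=4b(F-4sF_s).$$

Consider the operator

$$\mathcal L=\partial_s\,b\,\partial_s-\frac1{8b}\big(UV+VU+\bar U\bar V+\bar V\bar U\big)+\operatorname{div}_{\mathbb R^4}\big(c\,\nabla_{\mathbb R^4}\big).$$

It is real, of divergence form and elliptic near $0$. As the dimension is not two, it equals $\sqrt{\det g}\,\Delta_g$ for a real analytic metric $g$.

Its principal symbol on $dF$ is $bF_s^2-bF_s^2=0$, and

$$\mathcal LF=-2sF_s-\tfrac12(F-4sF_s)+\tfrac12F=0.$$

So $F$ is a harmonic morphism. Its critical set is the $s$-axis.

Suppose $F$ were a holomorphic function of $(w_1,w_2)$ alone in a smooth chart $(w_1,w_2,\sigma)$. Translation in $\sigma$ would then make its leading terms at nearby critical points linearly equivalent. But the leading term at $(0,0,s)$ is a product of four linear forms in $x,y$ with cross-ratio $(s+1)/(s-1)$, which is not constant. Hence no such chart exists.
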